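# The Berkovich spectrum of a Weyl algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** The space of multiplicative non-archimedean norms on the Weyl algebra $A_n$ is determined for every $n$, over any valued field of residue characteristic zero. It is canonically homeomorphic to the closed subset of the Berkovich affine space of dimension $2n$ on which the Poisson bracket satisfies $|\{f,g\}|\le |f||g|$.

The homeomorphism is given by reduction modulo large primes and restriction to the centre. We deduce the same description for Soibelman's quantum tori and quantum polydiscs with $|q-1|<1$, in every dimension.

## 1. Introduction

This paper determines the Berkovich spectra of two families of noncommutative algebras: the Weyl algebras $A_n$, and the quantum tori $T_q$ with $q$ close to $1$. The ground field $K$ carries a non-archimedean absolute value, possibly trivial, of residue characteristic zero. The spectrum of a $K$-algebra is the space of its multiplicative seminorms extending this absolute value [B]. For the trivially valued field $\mathbb C$, the spectrum of $A_n$ is thus the space of all real valuations of the Weyl skew field over $\mathbb C$.

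The commutative counterparts are the analytic affine space and the analytic torus. There every subvariety, polydisc or divisor supplies a point. In the noncommutative case these constructions are not available.

The spectra of quantum tori and polydiscs were introduced by Y. Soibelman. He showed that for $|q-1|<1$ they contain points attached to polydiscs ([S1], 5.1; [S2], Sect. 2). He also observed that more and more of the commutative spectrum reappears as $q$ tends to $1$. This leaves the problem of saying exactly which points survive quantization, and whether new ones appear.

The study of valuations on $A_1$ goes back to Shtipel'man [Sh]. The valuations on $A_1(\mathbb R)$ with residue field $\mathbb R$ were studied by Marshall and Zhang [MZ] and classified by Vukšić [V]. For skew polynomial rings in one variable see [GMR]. For general $n$, Hsiao [H] has recently studied the Gauss norms in the spectrum and its tropicalization. We know of no earlier description of the whole spectrum for $n\ge2$.

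Let $P_n$ be the polynomial algebra in $2n$ variables with its symplectic Poisson bracket. Call a seminorm on $P_n$ *admissible* if
$$|\{f,g\}|\le |f||g|\quad\text{for all } f,g .$$
Such seminorms are Poisson valuations in the sense of [HTWZ]. We show that the spectrum of $A_n$ is canonically homeomorphic to the space of admissible seminorms on $P_n$ (Theorem 7.7). In particular, every Poisson divisor on every birational model of symplectic affine space defines a valuation of the Weyl skew field (7.8).

The main step is Proposition 6.1, which holds for $A_n$ and $P_n$ alike. After extending the constants and enlarging the norm arbitrarily little, any admissible norm becomes a Gauss norm in tame coordinates. The operations which achieve this make sense for every norm and commute with reduction modulo $p$. This gives both the existence and the uniqueness of the correspondence.

In the last Section 8 we treat quantum tori, affine spaces and polydiscs. The points which survive quantization are exactly the admissible ones, and no new points appear (Theorem 8.4, Corollary 8.5). We do not treat positive residue characteristic or valuations of higher rank.

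Several of the tools are borrowed. The comparison of $A_n$ with $P_n$ through the centre modulo large primes is due to Tsuchimoto [T] and to Belov-Kanel and Kontsevich [BK], who used it for endomorphisms and automorphisms. The thickening of 3.1 is the operation by which Berkovich contracts analytic spaces ([B], Ch. 5, 6). Lemma 4.2 adapts the Andersén–Lempert decomposition into shears [AL]. Lemma 5.2 uses the classical Newton–Tschirnhaus approximation of a root.

## 2. The spaces $M(A_n)$, $M(P_n)$

**2.1.** A *seminorm* on a ring is a function $|\cdot|$ with values in $\mathbb R_{\ge0}$ such that $|0|=0$, $|1|=1$, $|fg|=|f||g|$ and $|f+g|\le\max(|f|,|g|)$. It is a *norm* if its kernel is zero. In characteristic zero, seminorms are always assumed to be trivial on $\mathbb Q$.

Sets of seminorms carry the topology of pointwise convergence. A net which is eventually bounded on each element has a convergent subnet.

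**2.2.** Let $L$ be a field of characteristic zero. The Weyl algebra $A_n(L)$ and the Poisson algebra $P_n(L)$ are generated by the *coordinates* $x_1,\dots,x_n,y_1,\dots,y_n$, with
$$\{y_i,x_j\}=\delta_{ij},\qquad \{x_i,x_j\}=\{y_i,y_j\}=0 .$$
In $A_n(L)$ the bracket denotes the commutator. We write $R=R(L)$ for either algebra, and $\operatorname{ad}f=\{f,\cdot\}$. The partial derivatives are $\partial_{x_i}=\operatorname{ad}y_i$ and $\partial_{y_i}=-\operatorname{ad}x_i$. Derivations are always $L$-linear.

A seminorm is *admissible* if $|\{f,g\}|\le|f||g|$ for all $f,g$. On $A_n(L)$ this is automatic. The kernel of an admissible seminorm is stable under the partial derivatives, so it is zero. Let $M(R)$ be the space of admissible norms on $R$. The absolute value on $L$ is not fixed here; it is part of the norm.

**2.3.** A word in the linear symplectic maps and the shears
$$x_i\mapsto x_i,\qquad y_i\mapsto y_i+\partial_{x_i}h\qquad(h\in L[x_1,\dots,x_n])$$
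defines an automorphism of $A_n(L)$ and an automorphism of $P_n(L)$. We call these *tame*. The image of the coordinates is a *tame system*, and its members are *tame coordinates*. Systems in $A_n$ and $P_n$ given by the same word are said to correspond.

If $H$ is a polynomial in linear forms with pairwise zero brackets, then $\exp\operatorname{ad}H$ is tame. In particular translations are tame.

**2.4.** A *coordinate subalgebra* $B$ is a subalgebra generated by part of a tame system. It is stable under $\operatorname{ad}t$ for every member $t$ of that system. Given an admissible norm and a derivation $\delta$ of $B$, set
$$\|\delta\|_B=\sup\frac{|\delta f|}{|f|},\qquad \varepsilon_B=\sup\frac{|\{f,g\}|}{|f||g|}\qquad(f,g\in B\setminus 0).$$
The norm extends to the skew field of fractions $D_B$ and to its completion $\hat D_B$. The bracket and the bounded derivations extend with the same bounds.

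**2.5.** Let $B=B'[z]$ be obtained from a coordinate subalgebra $B'$ by adding one more coordinate $z$. Set $\partial=\partial_z$ and $\rho=1/\|\partial\|_B$. Admissibility gives $\rho>0$.

**Lemma.** *Let $u=z-c$ with $c\in D_{B'}$. Then $|u|\ge\rho$. Write $f\in B$ as $\sum_{k\le N}p_ku^k$ with $p_k\in D_{B'}$. Then for every $j$*
$$\max_{k\ge j}|p_ku^k|=\max_{k\ge j}|\partial^kf|\,|u|^k. \tag{1}$$
*In particular*
$$\max_k|p_ku^k|\le(|u|/\rho)^N|f|. \tag{2}$$

*Proof.* The first claim follows from $\partial u=1$. For (1), note that $\frac1{j!}(\partial^jf)u^j=\sum_{k\ge j}\binom kjp_ku^k$, and that this system is unitriangular over $\mathbb Z$. ∎

**2.6.** Let $S$ be a ring with a seminorm, and let $\delta$ be a derivation with $|\delta f|\le r|f|$ for all $f$. Then
$$\Big|\sum f_k\tau^k\Big|=\max|f_k|r^k \tag{3}$$
is a seminorm on the Ore extension $S[\tau;\delta]$. This is Gauss's lemma: submultiplicativity is clear, and equality follows by looking at the last dominant coefficient of each factor.

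A norm is *Gauss on $B$*, with coordinates $t_1,\dots,t_d$, if $|\sum c_\alpha t^\alpha|=\max|c_\alpha t^\alpha|$ for $c_\alpha\in L$. The order of the factors is immaterial, since $|x_i||y_i|\ge1$. We use three facts.

* **(G1)** Any absolute value on $L$ and any radii with $|x_i||y_i|\ge1$ define an admissible Gauss norm on $R$, in any characteristic. It dominates every seminorm with the same values on $L$ and on the coordinates.
* **(G2)** For a Gauss norm, $\|\delta\|_B=\max_j|\delta t_j|/|t_j|$. In particular a Gauss norm on $R$ has $\varepsilon_R=\max_i(|x_i||y_i|)^{-1}$.
* **(G3)** An admissible norm is Gauss on $B$ if and only if $\|\partial_{t_j}\|_B\le1/|t_j|$ for all $j$.

These follow from (3), the Leibniz rule and (2) respectively.

## 3. Some operations on norms

Let $X$ be a tame coordinate or an element of $L$. When the constants are extended, we keep the same letters for the extended algebras.

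**3.1.** The *thickening* of a norm along $X$, with parameter $s>0$, is
$$|f|'=\max_k\big|(\operatorname{ad}X)^kf/k!\big|\,s^k .$$
It is a norm, being the pull-back of the norm (3) on $R[\eta]$, $|\eta|=s$, under $\exp(\eta\operatorname{ad}X)$. It satisfies $\|\operatorname{ad}X\|'_R\le1/s$. The norm of a derivation commuting with $\operatorname{ad}X$ does not increase.

**3.2.** To *shrink* $X$ to the radius $r>0$, first thicken along $X$ with $s=1/r$. Then adjoin an indeterminate $a$ to $L$, put $\tau=X-a$, and set
$$\Big|\sum f_k\tau^k\Big|=\max|f_k|'\,r^k\qquad(f_k\in R(L)).$$
By (3) this is a norm on $R(L)[a]$, and it extends to $R(L(a))$. If $X$ is a coordinate, we replace it by $\tau$ in its tame system. Shrinking $X=0$ just adjoins a constant of norm $r$.

**3.3.** Suppose that the norm is admissible. Let $\beta\in\hat D_R$ be algebraic over $L$ and have zero bracket with $R$. The *adjunction* of $\beta$ is the pull-back of the norm under $R(L(\beta))\to\hat D_R$.

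Every bounded derivation kills $\beta$. Hence, if $\beta\in\hat D_B$, the adjunction changes neither $\varepsilon_B$ nor the norm of a bounded derivation of $B$.

**3.4.** These three constructions will be called *operations*. An operation is *inside $B$* if $X\in B$, respectively $\beta\in\hat D_B$.

The *cost* of a thickening or shrinking is $\max(1,s|X|)$, and the cost of an adjunction is $1$. The cost of a sequence is the product of the costs.

An operation is *exact* if it leaves the norm on $R(L)$ unchanged. Adjunctions are exact, and so is a shrinking with $\|\operatorname{ad}X\|_R\le r$.

**Lemma.** *Apply to an admissible norm an operation of cost $\lambda$ inside a coordinate subalgebra $B$.*

*(i) The new norm is admissible, and $\varepsilon_B$ is multiplied by at most $\lambda$.*

*(ii) The norm of $f\in R(L)$ does not decrease. If $(\operatorname{ad}X)^{N+1}f=0$, it is multiplied by at most $\lambda^N$.*

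*(iii) Suppose that the operation is an adjunction, or that $X$ is zero or a coordinate of $B$. For each coordinate $t$ of $B$, the ratio $\|\operatorname{ad}t\|_B/|t|$ is multiplied by at most $\lambda$. It does not increase if $t\ne X$ and $\{t,X\}=0$.*

*Proof.* Adjunctions are covered by 3.3.

(i) A thickening does not increase $\varepsilon_B$, since $\exp(\eta\operatorname{ad}X)$ preserves the bracket. After a shrinking, the Leibniz rule bounds the new $\varepsilon_B$ by $\max(\varepsilon_B,\|\operatorname{ad}X\|'_B/r)$. Moreover $\|\operatorname{ad}X\|'_B\le\min(r,\varepsilon_B|X|)$. Taking $B=R$ gives admissibility.

(ii) This follows from $|(\operatorname{ad}X)^kf|\le|X|^k|f|$.

(iii) For a thickening, use that $\operatorname{ad}t$ commutes with $\operatorname{ad}X$. After a shrinking, $\operatorname{ad}t$ acts on $\sum f_k\tau^k$ coefficientwise, plus the term $\{t,X\}\,d/d\tau$. The norm of this term is $|\{t,X\}|/r\le\lambda\|\operatorname{ad}t\|_B$. The only coordinate whose norm can decrease is $X$, and it does so by a factor at most $\lambda$. ∎

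**3.5. Lemma.** *Let $X$ be a coordinate of $B$.*

*(i) Suppose that $\|\partial_X\|_B\le1/r$, and that $\|\partial_t\|_B\le1/|t|$ for the other coordinates $t$ of $B$. Then shrinking $X$ to $r$ gives a Gauss norm on $B$.*

*(ii) A Gauss norm on $B$ remains Gauss after thickening along $X$, shrinking $X$ to $r\le|X|$, shrinking $0$, or any adjunction.*

*Proof.* A thickening does not increase the norms of the partial derivatives. It changes the norm only of the coordinate $t$ conjugate to $X$, to $\max(|t|,s)$, and it makes $\|\partial_t\|_B\le1/s$. After a shrinking, the $\partial_t$ with $t\neq X$ act coefficientwise, and $\partial_\tau$ acts as $\partial_X+d/d\tau$. So (G3) gives every claim except the one about adjunctions.

After an adjunction the new norm is at most the Gauss norm $\gamma$, and equals $\gamma$ on $B(L)$. Since $D_B\otimes_LL(\beta)$ is a skew field, every nonzero $f\in B(L(\beta))$ has a multiple $gf\in B(L)\setminus0$ with $g\in B(L(\beta))$. Then $|g||f|=\gamma(g)\gamma(f)$ forces $|f|=\gamma(f)$. ∎

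## 4. Two lemmas

In this section the norm is admissible.

**4.1.** Keep the notation of 2.5 and assume that the norm is Gauss on $B'$.

**Lemma.** *Let $u=z-c$ with $c\in B'$, and put $w=|u|$. Suppose that $|F(u)|<w^m$ for a polynomial $F=T^m+\sum_{j<m}\kappa_jT^j$ over $L$ with $|\kappa_j|\le w^{m-j}$. Then there is $\beta\in\hat D_B$, algebraic over $L$ and having zero bracket with $R$, such that $|u-\beta|<w$.*

*Proof.* Let $\hat L\subset E$ be the closures of $L\subset L(u)$ in $\hat D_B$. They are complete commutative fields. In an algebraic closure of $E$, some root of $F$ lies in the disc $|T-u|<w$. Among the elements of this disc which are algebraic over $L$, choose $\beta$ of least degree over $\hat L$.

Divide its conjugates $\beta_i$ over $\hat L$ into classes by the relation $|\beta_i-\beta_j|<w$. The Galois group permutes the classes transitively. The mean of the class of $\beta$ lies in the disc, and its degree is at most the number of classes. So every class has one element, and $|\beta_i-\beta_j|=w$ for $i\ne j$. By Krasner's lemma $\beta\in E$. In the Poisson case every $\operatorname{ad}f$ kills $\beta$, and we are done.

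Now let $R=A_n$. We claim that $|\{t,u\}|<|t|w$ for each coordinate $t$ of $B'$. Suppose not, and let $|\cdot|_\lambda$ be the thickening along $t$ with parameter $\lambda/|t|$. For $\lambda>1$ we have $|u|_\lambda>w$, so $|F(u)|_\lambda=|u|_\lambda^m>w^m$. But $|F(u)|_\lambda\to|F(u)|$ as $\lambda\to1$, a contradiction. By (G2), it follows that $\theta:=\|\operatorname{ad}u\|_{B'}<w$.

Put $\delta=\operatorname{ad}\beta$, acting on $\hat D_B$, and $\chi(T)=\prod_{i\ne j}(T-\beta_i+\beta_j)$. Then $\chi(\delta)\delta=0$ and $\|\delta\|\le w$. All roots of $\chi$ have absolute value $w$, so $|\delta v|=w|v|$ for $v$ in the image of $\delta$. This image is stable under $\operatorname{ad}u$, which commutes with $\delta$. Since $\|\operatorname{ad}u-\delta\|<w$, the operator $\operatorname{ad}u$ also multiplies norms on the image by $w$. Hence for $f\in B'$ and all $k$,
$$w^k|\delta f|=|\delta(\operatorname{ad}u)^kf|\le w\theta^k|f| .$$
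Thus $\delta f=0$. So $\beta$ commutes with $B'$ and with $u$, and is central in $\hat D_B$. Each coordinate of $R$ acts on $\hat D_B$ by a bounded derivation, which must kill the central algebraic element $\beta$. ∎

**4.2.** Let $Z_k=L[x_1,\dots,x_k]$. Let $R_k$ be the subalgebra generated by $x_1,\dots,x_n,y_{k+1},\dots,y_n$; it is the centralizer of $Z_k$ for the bracket. Fix $k<n$ and put $B'=R_{k+1}$, $X=x_{k+1}$, $z=y_{k+1}$.

**Lemma.** *Suppose that the norm is Gauss on $B'$, with $|x_i|=|y_i|$ for $i>k+1$. Let $c\in B'$ satisfy $|X|\,\|\operatorname{ad}c\|_{B'}\le\theta<1$. Then there are tame automorphisms $g$, fixing $Z_{k+1}$ pointwise and isometric on $B'$, such that*
$$g(z)=z-c+e$$
*with $e\in B'$ of arbitrarily small norm.*

*Proof.* Put $r_i=|x_i|\ge1$ for $i>k+1$. A monomial of degree $d_i$ in $x_i,y_i$ is a rational linear combination of powers $\ell_i^{j}$, where $j\le d_i$ and $\ell_i\in x_i+\mathbb Zy_i$. So each term $v$ of $c$ is a sum of elements
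$$h=\kappa\,x_1^{\alpha_1}\cdots x_{k+1}^{\alpha_{k+1}}\prod_{i>k+1}\ell_i^{j_i},\qquad |h|\le|v| ,$$
involving only pairs $(x_i,y_i)$ which occur in $v$. By (G2), $\|\operatorname{ad}h\|_{B'}\le|h|\max_{j_i>0}r_i^{-2}$. On the other hand, $\|\operatorname{ad}c\|_{B'}\ge|v|r_i^{-2}$ whenever the $i$-th pair occurs in $v$. Therefore $c=h_1+\dots+h_N$, with each $h_l$ of the above form and
$$|h_l|\le|c|,\qquad \|\operatorname{ad}h_l\|_{B'}\le\theta/|X| .$$

Let $H_l$ be the rational multiple of $Xh_l$ with $\partial_XH_l=h_l$. The automorphism $g_l=\exp\operatorname{ad}H_l$ is tame, fixes $Z_{k+1}$, and sends $z$ to $z-h_l$. Since $X$ is central in $B'$, we have $|g_lf-f|\le\theta|f|$ for $f\in B'$. For $g=g_1\cdots g_N$ we get
$$g(z)=z-\sum_lg_1\cdots g_{l-1}(h_l)=z-c+c_1 ,$$
where $|c_1|\le\theta|c|$ and $\|\operatorname{ad}c_1\|_{B'}\le\theta/|X|$. Thus $z-c=g(z-g^{-1}c_1)$, and we may repeat the construction with $g^{-1}c_1$. After $m$ repetitions the error has norm at most $\theta^m|c|$. ∎

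## 5. Adding one coordinate

Let $B=B'[z]$, $\partial$ and $\rho$ be as in 2.5. Assume that the norm is admissible, and Gauss on $B'$ with coordinates $t_1,\dots,t_d$. In 5.1–5.3 we also assume that
$$\sigma:=\max_j\|\operatorname{ad}t_j\|_R/|t_j|<1 .$$

**5.1.** Consider sequences which consist of shrinkings of the $t_j$ to smaller radii and of adjunctions inside $B$. By 3.4(iii), such a sequence is exact if its cost is less than $1/\sigma$. It then preserves $\rho$, the Gauss property on $B'$, and the inequality $\sigma<1$. Only such sequences are used in 5.2 and 5.3.

A *contraction* is a shrinking of all the $t_j$, each by a factor at least $\lambda$ for some $\lambda>1$. Write $t_j=a_j+\tau_j$. Expanding monomials shows that $|f-f(a)|\le|f|/\lambda$ for $f$ in the old algebra $B'$. Consequently every element $p$ of the old $D_{B'}$ satisfies $|p-\kappa|\le|p|/\lambda$ for some new constant $\kappa$. By the geometric series, $p$ is also a limit of elements of the new $B'$.

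**5.2. Lemma.** *For every $\mu>1$ there is a sequence as in 5.1, of cost at most $\mu$, after which $|z-c|<\mu\rho$ for some $c\in B'$.*

*Proof.* Choose $f\in B$ with $\rho_1:=|f|/|\partial f|<\mu\rho$. It suffices to find $c\in D_{B'}$ with $|z-c|\le\rho_1$, because one more contraction lets us approximate $c$ in $B'$. We shall use at most $\deg_zf+1$ contractions in all, so their total cost can be made arbitrarily close to $1$.

For $w>0$, let $m(w)$ be the largest $j$ for which $|\partial^jf|w^j$ is maximal. This function is nondecreasing, and exact operations do not change it. Take $u=z-c$ with $|u|>\rho_1$, and put $m=m(|u|)$. Then $m\ge1$. We show how to reach either $|u|\le\rho_1$ or a smaller value of $m$. Put
$$w_0=\frac{|\partial^{m-1}f|}{|\partial^mf|}\le|u|,\qquad \theta=\max_{k>m}\frac{|\partial^kf|\,|u|^{k-m}}{|\partial^mf|}<1 .$$

Write $\partial^{m-1}f=\sum q_ju^j$. By (1), $|q_1|=|\partial^mf|$ and $|q_ju^j|\le\theta|q_1u|$ for $j\ge2$. Hence
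$$u_1:=u+q_1^{-1}q_0=q_1^{-1}\Big(\partial^{m-1}f-\sum_{j\ge2}q_ju^j\Big)$$
has norm at most $\max(w_0,\theta|u|)$. Replace $u$ by $u_1$ and repeat as long as $m(|u|)=m$. The number $\theta$ does not increase. So after finitely many steps either $m$ has dropped or $|u|=w_0$.

It remains to treat the case $|u|=w_0>\rho_1$ with $m(w_0)=m$. Write $f=\sum p_ju^j$. By (1), $p_mu^m$ is the last term of maximal norm, and
$$|f|<|\partial f||u|\le|p_mu^m| .$$
Perform a contraction, and choose constants $\kappa_j$ with $|p_m^{-1}p_j-\kappa_j|<w_0^{m-j}$ for $j<m$. Then $|u^m+\sum_{j<m}\kappa_ju^j|<w_0^m$. This inequality persists when $c$ is replaced by a nearby element of $B'$. Lemma 4.1 now gives $\beta$ with $|u-\beta|<w_0$. Adjoin $\beta$ and replace $u$ by $u-\beta$. Since $m(w)<m$ for $w<w_0$, the value of $m$ has dropped. ∎

**5.3.** Call $u=z-c$, with $c\in B'$, *centred* if the following holds for every $\mu>1$. There are a field $L_1\supset L$ and an admissible extension of the norm to $R(L_1)$, Gauss on $B'(L_1)$ and with the same $\rho$, such that $|u-\kappa|\le\mu\rho$ for some $\kappa\in L_1$.

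If $u$ is centred, so is $u+e$ for $e\in B'$ with $|e|\le\rho$. The property also survives a shrinking of $0$, which can be performed over $L_1$ as well.

**Lemma.** *For every $\mu>1$ there is a sequence as in 5.1, of cost at most $\mu$, after which there is a centred element $u$ with $|u|\le\mu\rho$.*

*Proof.* Choose $\lambda>1$ with $\lambda^{2d+1}<\min(\mu,1/\sigma)$. Lemma 5.2, applied with $\lambda$, gives a field $L_0$ and an element $u$ with $|u|<\lambda\rho$. Then shrink each $t_j$ by the factor $\lambda^2$. Let $L$ be the resulting field and $r_j$ the resulting radii. We claim that $u$ is centred over $L$.

Let $1<\mu'<\lambda$. Return to $L_0$ and apply Lemma 5.2 with $\mu'$. This gives $u'=z-c'$ with $|u'|<\mu'\rho$. So $e=u-u'$ lies in $B'$ and $|e|<\lambda\rho$. Now shrink the coordinates of $B'$ to the radii $r_j$, obtaining a field $L_1$. The total cost from $L_0$ to $L_1$ is $\lambda^{2d}$, so all these operations are exact. In the last contraction each factor exceeds $\lambda$. By 5.1, $|e-\kappa|<\rho$ for some $\kappa\in L_1$, whence $|u-\kappa|\le\mu'\rho$.

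Over both $L$ and $L_1$, the final coordinates have the form $\tau_j=t_j-a_j$, where the $t_j$ are the coordinates over $L_0$ and the $a_j$ are constants. In both cases
$$\Big|\sum f_\alpha\tau^\alpha\Big|=\max|f_\alpha|r^\alpha\qquad(f_\alpha\in R(L_0)).$$
Identifying the $a_j$ therefore embeds $R(L)$ isometrically in $R(L_1)$. ∎

**5.4. Lemma.** *Let $u$ be centred.*

*(i) One has $\varepsilon_B\le(|u|/\rho)\max_j\|\operatorname{ad}t_j\|_B/|t_j|$.*

*(ii) Suppose that some tame system contains $u$ together with coordinates of $B'$ in which the norm is Gauss. Then shrinking $u$ to the radius $\rho$ is exact and gives a Gauss norm on $B$.*

*Proof.* Take $L_1$ and $\kappa$ as in 5.3. By (2), an element $f\in B$ of degree $N$ in $z$ is a sum of monomials in $t_1,\dots,t_d,u-\kappa$, each of norm at most $\mu^N|f|$. Since $|u-\kappa|\ge\rho$, the brackets of these generators satisfy the bound in (i). The Leibniz rule and $\mu\to1$ give (i).

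In the same way, a derivation $\delta$ of $B$ which preserves $B'$ and kills $u$ satisfies $\|\delta\|_B=\|\delta\|_{B'}$. Also $\partial_u=\partial$ on $B$. So Lemma 3.5(i) applies with $r=\rho$. Finally $\operatorname{ad}u=\operatorname{ad}(u-\kappa)$ gives $\|\operatorname{ad}u\|_R\le\rho$, so the shrinking is exact. ∎

**5.5.** We say that a property is reached by *small operations* if the following holds. For every finite set $F\subset R$ and every $\mu>1$, it is reached by a finite sequence of operations which has cost at most $\mu$ and multiplies the norm of each element of $F$ by at most $\mu$.

We now drop the assumption $\sigma<1$.

**Corollary.** *Let $\lambda>1$. By small operations, along the $t_j$ or adjunctions inside $B$, one reaches the following situation. The norm is Gauss on $B'$, there is a centred $u$ with $|u|\le\lambda\rho$, and $\varepsilon_B<1$.*

*Proof.* Thicken along each $t_j$ with parameter $\lambda_1/|t_j|$, where $\lambda_1>1$ and $|t_j|$ is the initial norm. Each thickening costs at most $\lambda_1^2$. By 3.4(ii), they are as small as we wish when $\lambda_1$ is close to $1$. The $\operatorname{ad}t_j$ commute, so afterwards $\sigma\le1/\lambda_1$.

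Now apply Lemma 5.3 with $\mu$ so close to $1$ that $\mu\le\lambda$ and $\mu^2\sigma<1$. By 3.4(iii) and 5.4(i), we then have $\varepsilon_B<1$. ∎

## 6. Reduction to Gauss norms

**6.1. Proposition.** *Suppose that an admissible norm is Gauss on $Z_k$. By small operations inside $R_k$, it can be made Gauss on $R_k$ in a tame system whose coordinates $x_1,\dots,x_k$ differ from the old ones by constants.*

*In particular, taking $k=0$, any admissible norm on $R$ can be made Gauss in a tame system by small operations.*

*Proof.* We use descending induction on $k$. For $k=n$ we have $R_n=Z_n$. Let $k<n$, and fix $F$ and $\mu$. We make six steps in 6.2–6.5. Each step has cost at most $\mu$ and multiplies the norms of the elements of $F$ by at most $\mu$. Since $\mu$ is arbitrary, this suffices.

**6.2.** *First step.* Apply Corollary 5.5 to $Z_k\subset Z_{k+1}$. The centred element $x_{k+1}-c$, with $c\in Z_k$, is the image of $x_{k+1}$ under $\exp\operatorname{ad}(-cy_{k+1})$. This automorphism is tame and fixes $Z_k$. By 5.4(ii) we make the norm Gauss on $Z_{k+1}$, at a cost arbitrarily close to $1$. By induction we then make it Gauss on $R_{k+1}$.

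From now on $B=R_k$. Choose $N\ge1$ such that $(\operatorname{ad}t)^{N+1}F=0$ for all the present coordinates $t$. Then choose $\lambda>1$ with $\lambda^{2N}\le\mu$.

*Second step.* Apply Corollary 5.5 to $R_{k+1}\subset B$, with this $\lambda$. The coordinates change only by constants. By 5.4(i), some coordinate $X$ of $R_{k+1}$ now satisfies
$$\varepsilon_B\le\lambda\|\operatorname{ad}X\|_B/|X| .$$
Since $\varepsilon_B>0$, it is not one of $x_1,\dots,x_k$. After a signed permutation of the coordinates with indices greater than $k$, we may assume that $X=x_{k+1}$. This may change $R_{k+1}$, but the norm is still Gauss on $Z_{k+1}$. Putting $\rho=1/\|\operatorname{ad}X\|_B$, we have
$$\varepsilon_B<1,\qquad \varepsilon_B|X|\rho\le\lambda,\qquad(\operatorname{ad}X)^{N+1}F=0 .$$

**6.3.** Consider small operations inside $R_{k+1}$ which end with a Gauss norm on $Z_{k+1}$. They have the following effects.

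* They do not increase $|X|$. Indeed, the norm of the old $X$ is unchanged, since $X$ is central in $R_{k+1}$, and the new $X$ is a Gauss coordinate differing from it by a constant.
* They multiply $\varepsilon_B$ by at most their cost, by 3.4(i).
* They increase $\rho$ by at most a factor arbitrarily close to $1$. To see this, add to $F$ an element $h\in B$ with $|h|/|\{X,h\}|$ close to $\rho$.

*Third step.* Apply the induction hypothesis again, to make the norm Gauss on $B'=R_{k+1}$. By the remarks above, we can arrange that
$$\varepsilon_B<1,\qquad\varepsilon_B|X|\rho<\lambda^2 . \tag{4}$$

**6.4.** Let $\gamma$ be the maximum of $\|\operatorname{ad}t\|_B/|t|$ over the coordinates $t\ne X$ of $B'$. Then $\gamma\le\varepsilon_B$.

*Fourth step.* Shrink $X$ to the radius $r=|X|/\lambda^2$. By 3.4(ii) and the choice of $\lambda$, this respects the bound $\mu$. By 3.4(iii) it does not increase $\gamma$.

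The new value of $\rho$ is $\max(\rho,1/r)$. Indeed, if $1/r\le\rho$, the thickening is trivial on $B$. Otherwise some $h\in B$ has $|\{X,h\}|>r|h|$, and then $|\{X,h\}|'=r|h|'$.

So $|X|\rho$ is replaced by $\max(|X|\rho/\lambda^2,1)$. By (4) we now have
$$\gamma\,|X|\,\rho<1 .$$

**6.5.** *Fifth step.* Apply Corollary 5.5 to $B=B'[z]$, where $z=y_{k+1}$. By 6.3 and 3.4(iii), we can do so in such a way that the centred element $u=z-c$ satisfies
$$|u|\le\mu\rho,\qquad\theta:=\gamma\,|X|\,|u|<1 .$$
For a coordinate $t\ne X$ of $B'$ we have $|\{t,c\}|=|\{t,u\}|\le\theta|t|/|X|$. Also $\{X,c\}=0$. Hence (G2) gives $|X|\,\|\operatorname{ad}c\|_{B'}\le\theta$.

*Sixth step.* By shrinking $0$, adjoin constants which allow us to rescale the pairs $(x_i,y_i)$, $i>k+1$, so that $|x_i|=|y_i|$. Lemma 4.2 gives a tame automorphism $g$ with $g(z)=u+e$ and $|e|<\rho$. In the system obtained by applying $g$, the norm is still Gauss on $B'$, and the coordinate $g(z)$ is centred. By 5.4(ii), an exact shrinking of cost $|u|/\rho\le\mu$ makes the norm Gauss on $B=R_k$. ∎

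## 7. The comparison of the spectra

**7.1.** Let $k$ be a field of characteristic $p>2$. The elements $x_i^p,y_i^p$ are central in $A_n(k)$. So there is an injective ring homomorphism
$$\operatorname{Fr}:P_n(k)\to A_n(k)$$
which raises the constants and the coordinates to the $p$-th power. It commutes with tame automorphisms, as in [BK]. For linear maps this is clear. For shears it follows from Jacobson's identity $(y_i+f)^p=y_i^p+f^p+\partial_{x_i}^{p-1}f$ with $f=\partial_{x_i}h$, since $\partial_{x_i}^p=0$.

A norm $\psi$ on $A_n(k)$ thus gives a norm $\psi^\flat(f)=\psi(\operatorname{Fr}f)^{1/p}$ on $P_n(k)$.

A *reduction* of $L$ consists of a subring $\Lambda\subset L$, a homomorphism $\phi$ from $\Lambda$ to such a field $k$, and a norm $\psi$ on $A_n(k)$.

**Definition.** Norms $\nu$ on $A_n(L)$ and $\xi$ on $P_n(L)$ are *matched* if there is a net of reductions $(\Lambda_i,\phi_i,\psi_i)$ such that each element of $L$ eventually lies in $\Lambda_i$, and
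$$\psi_i(\phi_if)\to\nu(f)\quad(f\in A_n(L)),\qquad\psi_i^\flat(\phi_if)\to\xi(f)\quad(f\in P_n(L)).$$

The characteristics then tend to infinity. The definition says that any finite number of values of $\nu$ and $\xi$ can be approximated by one reduction. Hence the set of matched pairs is closed.

**7.2. Lemma.** *Let $\nu$ and $\xi$ be matched.*

*(i) They remain matched after restriction to a subfield of $L$, and after applying the same tame word.*

*(ii) They agree on $L[x_1,\dots,x_n]$ and on corresponding tame coordinates.*

*(iii) For $l\le n$ and $L'=L(x_{l+1},\dots,x_n)$, they induce matched norms on $A_l(L')$ and $P_l(L')$.*

*(iv) They remain matched after the same thickening or shrinking, performed along corresponding tame coordinates or along a constant.*

*Proof.* Part (i) follows from 7.1. Parts (ii) and (iii) hold because $\operatorname{Fr}$ is the $p$-th power map on $k[x_1,\dots,x_n]$. In (iii), the subring of $L'$ is the localization of $\Lambda_i[x_{l+1},\dots,x_n]$ at the kernel of $\phi_i$.

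For (iv) we may assume that $X$ is $x_1$ or a constant. With divided powers of $\operatorname{ad}X$, the formulas of 3.1 and 3.2 define norms in characteristic $p$ as well. They commute with $\psi\mapsto\psi^\flat$. Indeed, $\operatorname{Fr}$ commutes with the substitution $y_1\mapsto y_1-\eta$ if we set $\operatorname{Fr}\eta=\eta^p$, and
$$\operatorname{Fr}\Big(\sum f_k\tau^k\Big)=\sum\operatorname{Fr}(f_k)\,\tau^{pk}.$$
Each new value is given by finitely many old values, so the formulas pass to the limit. For a shrinking, the subring of $L(a)$ is the localization of $\Lambda_i[a]$ at the kernel of $\phi_i$. ∎

**7.3. Lemma.** *Let $\nu$ and $\xi$ be matched, and let $L'/L$ be finite. Any extension of one of the two norms to $L'$ is matched with some extension of the other.*

*Proof.* Let $L''=L(\beta)$ be a Galois closure of $L'$. We first construct one matched pair of extensions to $L''$. Eventually $\Lambda_i$ contains the coefficients of the minimal polynomial of $\beta$. Then $\phi_i$ extends to a map $\Lambda_i[\beta]\to k_i'$, where $[k_i':k_i]\le[L'':L]<p$.

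The skew field of fractions $D$ of $A_n(k_i)$ has degree $p^n$ over its centre $Z$. Its completion for $\psi_i$ is $D\otimes_Z\hat Z$. This remains a division algebra over a composite of $\hat Z$ and $k_i'$, because the degree of that extension is prime to $p$. The absolute value of a complete field extends to any finite-dimensional division algebra over it. So $\psi_i$ extends to $A_n(k_i')$. The norms of the images of $\beta$ are eventually bounded, and a convergent subnet gives matched extensions $\nu''$ and $\xi''$.

It remains to show that any extension $\nu'$ of $\nu$ to $L'$ is the restriction of a Galois conjugate of $\nu''$. The argument for $\xi$ is the same. Let $\hat D=\hat D_R$ be formed with $\nu$. The ring $\hat D\otimes_LL''$ is semisimple, and the Galois group permutes its simple factors transitively. One factor is the completed skew field of $\nu''$, so each factor is the completed skew field of a conjugate of $\nu''$.

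The completed skew field of $\nu'$ is a factor of $\hat D\otimes_LL'$, so it embeds in one of these factors. Norms on a finite-dimensional space over $\hat D$ are equivalent, and equivalent multiplicative norms are equal. Hence the embedding is isometric. ∎

**7.4. Lemma.** *Gauss norms on $A_n(L)$ and $P_n(L)$ with the same absolute value on $L$ and the same radii are matched.*

*Proof.* If $\psi$ is Gauss, then $\psi^\flat$ is Gauss with the same radii. So it suffices to do the following. Given $c_1,\dots,c_m\in L^\times$ with $c_1=2$, we map $\Lambda=\mathbb Z[c_i^{\pm1}]$ to a valued field of positive characteristic so that $(\log|\phi c_i|)$ is close to $v=(\log|c_i|)$. If $v=0$, any residue field of a maximal ideal of $\Lambda$ will do, with the trivial absolute value.

Otherwise choose a finite generating set $S$ of the group $\mathbb Z^m$ such that the cone
$$C=\{w:\langle\alpha,w\rangle<0\text{ for all }\alpha\in S\}$$
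is a narrow neighbourhood of the ray through $v$. Put $\Lambda_0=\mathbb Z[c^\alpha:\alpha\in S]$ and $d=\prod_{\alpha\in S}c^\alpha$, so that $\Lambda=\Lambda_0[d^{-1}]$. The ideal $\mathfrak q$ generated by the $c^\alpha$ consists of elements of absolute value less than $1$. Hence $\Lambda_0/\mathfrak q=\mathbb Z$.

Choose a prime number $p$ lying in none of the finitely many height one primes which contain $d$. Let $\mathfrak m=(p,\mathfrak q)$, and let $\mathfrak p\subset\mathfrak m$ be a prime minimal over $p$. Then $d\notin\mathfrak p$. Take a discrete valuation of the fraction field of $\Lambda_0/\mathfrak p$ centred at $\mathfrak m$. Its vector $(\log|\phi c_i|)$ lies in $C$, and after rescaling it is close to $v$. ∎

**7.5. Proposition.** *Two admissible norms on $R(L)$ which are matched with the same norm on the other algebra are equal.*

*Proof.* Denote the two norms by $\nu_1,\nu_2$ and the third by $\xi$. Fix $f\in R(L)$ and $\mu>1$. By Proposition 6.1, a sequence of operations takes $\nu_1$ to a norm $\nu_1^*$ which is Gauss in a tame system and has $\nu_1^*(f)\le\mu\nu_1(f)$.

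Apply the same thickenings and shrinkings to $\xi$ and $\nu_2$. At each adjunction, use Lemma 7.3 to extend first $\xi$ and then $\nu_2$. We obtain norms $\xi^*$ and $\nu_2^*$ such that both $\nu_1^*$ and $\nu_2^*$ are matched with $\xi^*$. By 7.2(ii), $\nu_1^*$ and $\nu_2^*$ agree on the constants and on the final coordinates. So $\nu_2^*\le\nu_1^*$ by (G1). No operation decreases a norm, and therefore
$$\nu_2(f)\le\nu_2^*(f)\le\nu_1^*(f)\le\mu\nu_1(f).$$
Hence $\nu_2\le\nu_1$, and equality follows by symmetry. ∎

**7.6. Proposition.** *Every admissible norm $\nu$ on $R(L)$ is matched with an admissible norm $\xi$ on the other algebra such that $\varepsilon(\xi)\le\varepsilon(\nu)$.*

Here $\varepsilon$ is the constant of 2.4 for the whole algebra.

*Proof.* Let $F\subset R(L)$ be a finite set containing the coordinates, and let $\mu>1$. Take $\nu^*$ as in Proposition 6.1. On the other algebra, let $\xi^*$ be the Gauss norm in the corresponding tame system, with the same constants and radii. It is admissible, and it is matched with $\nu^*$ by 7.4 and 7.2(i). By (G2) and 3.4(i),
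$$\varepsilon(\xi^*)=\varepsilon(\nu^*)\le\mu\,\varepsilon(\nu).$$

Restrict both norms to the algebras over $L$, and let $F$ grow and $\mu$ tend to $1$. The restrictions of $\nu^*$ converge to $\nu$. By 7.2(ii), those of $\xi^*$ are eventually bounded on each element. Any limit point $\xi$ has the required properties. ∎

**7.7.** Propositions 7.5 and 7.6 yield our main result.

**Theorem.** *Let $L$ be a field of characteristic zero. Every $\nu\in M(A_n(L))$ is matched with exactly one admissible norm $\Phi(\nu)$ on $P_n(L)$, and*
$$\Phi:M(A_n(L))\longrightarrow M(P_n(L))$$
*is a homeomorphism. It commutes with tame automorphisms and with restriction to subfields. It preserves Gauss norms, the restriction to $L[x_1,\dots,x_n]$, and the constant $\varepsilon$.*

*In particular, for a non-archimedean valued field $K$ of residue characteristic zero, the Berkovich spectrum of $A_n(K)$ is homeomorphic to*
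$$\big\{\xi\in\mathbb A^{2n,\mathrm{an}}_K:\ |\{f,g\}|_\xi\le|f|_\xi|g|_\xi\ \text{ for all } f,g\big\}.$$

*Proof.* Only continuity remains to be checked. Let $\nu_j\to\nu$. By 7.2(ii), the net $\Phi(\nu_j)$ is eventually bounded on each element. Each of its limit points is admissible and matched with $\nu$, so it equals $\Phi(\nu)$. The same argument applies to $\Phi^{-1}$. ∎

**7.8. Example.** Let $K=\mathbb C$ with the trivial absolute value. Let $E$ be a prime divisor on a normal variety birational to $\mathbb A^{2n}$. The norm $\exp(-\operatorname{ord}_E)$ is admissible exactly when the local ring of $E$ is a Poisson subalgebra whose maximal ideal is Poisson. For $n=1$ this says that $dx\wedge dy$ has a pole along $E$. Each such $E$ gives a valuation of the Weyl skew field, and different divisorial valuations give different ones.

## 8. Quantum tori and quantum polydiscs

**8.1.** Let $K$ be complete, of residue characteristic zero. Let $q=(q_{ij})$ be a multiplicatively alternating $m\times m$ matrix with $|q_{ij}-1|<1$, and put $\omega_{ij}=\log q_{ij}$. The quantum torus $T_q$ and the Poisson torus $T_\omega$ are generated over $K$ by $X_1^{\pm1},\dots,X_m^{\pm1}$, with
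$$X_iX_j=q_{ij}X_jX_i,\qquad\text{respectively}\qquad\{X_i,X_j\}=\omega_{ij}X_iX_j .$$
Write $T$ for either algebra, and $M_K(T)$ for the space of admissible seminorms extending the absolute value of $K$. On $T_q$ every seminorm is admissible.

Take a complete extension $L$ of $K$, constants $b_i\in L^\times$, and matched admissible norms on $A_n(L)$ and $P_n(L)$ for some $n$. Let $\zeta_1,\dots,\zeta_m$ be affine-linear forms in the coordinates, with $\{\zeta_i,\zeta_j\}=\omega_{ij}$ and $|\zeta_i|<1$. Pulling back along
$$X_i\mapsto b_i\exp\zeta_i$$
gives a point of $M_K(T_q)\times M_K(T_\omega)$, which we call an *exponential pair*. Let $\Gamma$ be the closure of the set of exponential pairs. The two members of a pair in $\Gamma$ agree on each $X_i$.

**8.2.** Let $\delta_i$ be the derivation of $T$ with $\delta_iX_j=\omega_{ij}X_j$. Every $\nu\in M_K(T)$ satisfies $\nu(\delta_if)\le\nu(f)$. In the Poisson case this is because $\delta_i=X_i^{-1}\operatorname{ad}X_i$. In the quantum case $\delta_i$ is the logarithm of conjugation by $X_i$, which is an isometry.

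Fix $r<1$ with $r^2>\max|\omega_{ij}|$, and set
$$\nu_r(f)=\max_{\alpha\in\mathbb N^m}\nu(\delta^\alpha f)\,r^{-|\alpha|}.$$
The terms tend to zero geometrically, locally uniformly in $\nu$. As in 3.1, $\nu_r$ is an admissible seminorm. It depends continuously on $\nu$, and $\nu_r\to\nu$ as $r\to1$.

Adjoin to $T$ elements $\tau_1,\dots,\tau_m$ with $\{\tau_i,f\}=\delta_if$ and $\{\tau_i,\tau_j\}=\omega_{ij}$. By (3) and the Leibniz rule,
$$\Big|\sum f_\alpha\tau^\alpha\Big|=\max\nu_r(f_\alpha)\,r^{|\alpha|} \tag{5}$$
is an admissible seminorm. In the completion, the elements $v_i=X_i\exp(-\tau_i)$ have zero bracket with everything. Making a normal element central by cancelling its action against an adjoined torus element is a device from the theory of prime spectra of quantum algebras; see [G], 7.4.1.

After a $K$-linear change, the $\tau_i$ consist of $l$ canonical pairs and of elements $c_1,\dots,c_{m-2l}$ having zero bracket with all the $\tau_i$. So (5) gives a seminorm on $A_l(K[v,c])$, respectively on $P_l(K[v,c])$.

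This seminorm is a norm. Indeed, a nonzero element maps to a finite sum $\sum_\beta X^\beta e^{-\beta\cdot\tau}g_\beta(\tau)$ with nonzero polynomials $g_\beta$ over $K$. The series $e^{-\beta\cdot\tau}g_\beta$ are linearly independent, being generalized eigenvectors of the $\partial/\partial\tau_i$ with distinct eigenvalues. So the coefficients of the $\tau^\alpha$ in the sum span the same $K$-space as the $X^\beta$, and they cannot all lie in the kernel of $\nu_r$.

We thus obtain an admissible norm $\tilde\nu_r$ over the field $K(v,c)$, depending continuously on $\nu$. Its pull-back along $X_i\mapsto v_i\exp\tau_i$ is $\nu_r$.

**8.3. Lemma.** *If $(\nu,\xi)\in\Gamma$, then $\tilde\nu_r$ and $\tilde\xi_r$ are matched.*

*Proof.* By continuity we may assume that the pair is exponential. In the notation of 8.1, shrink $\zeta_1,\dots,\zeta_m$ in turn to the radius $r$, and write $\tau_i=\zeta_i-a_i$. The norms remain matched by 7.2(iv). They also remain matched after completing the field of constants, since $\Phi$ commutes with restriction and the extension to the completion is unique. Call the completed field $L'$.

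The thickening along $\zeta_j$ shifts $\tau_i$ by an element of norm $|\omega_{ij}|/r<r$. So the final norm is
$$\Big|\sum f_\alpha\tau^\alpha\Big|=\max_{\alpha,\beta}\big|(\operatorname{ad}\zeta)^\beta f_\alpha\big|\,r^{|\alpha|-|\beta|}\qquad(f_\alpha\in R(L)).$$
For this norm we still have $|\zeta_i|<1$, and hence $|a_i|<1$. The map $X_i\mapsto b_i\exp\zeta_i$ takes $\delta_i$ to $\operatorname{ad}\zeta_i$. Therefore the final norm induces (5), with $v_i=b_i\exp a_i\in L'$.

After an affine symplectic change over $L'$, the $l$ canonical pairs of 8.2 are the first $l$ coordinate pairs, and the $c_j$ lie in $L'[x_{l+1},\dots,x_n]$. Now apply 7.2(iii), and restrict to the subfield $K(v,c)$. ∎

**8.4. Theorem.** *The set $\Gamma$ is the graph of a homeomorphism $M_K(T_q)\to M_K(T_\omega)$. This homeomorphism preserves the values $|X_i|$ and commutes with restriction to the torus generated by any subset of the $X_i$.*

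*Proof.* Let $\nu\in M_K(T)$. Apply Theorem 7.7 to $\tilde\nu_r$ over the completion of $K(v,c)$. This shows that $\nu_r$ belongs to an exponential pair. The other members of these pairs take the values $\nu(X_i)$ on the $X_i$, so they lie in a compact set. Letting $r\to1$ shows that $\nu$ belongs to a pair in $\Gamma$.

Suppose that $\xi$ and $\xi'$ are both paired with $\nu$. By Lemma 8.3 and Theorem 7.7, $\tilde\xi_r=\tilde\xi'_r$. Hence $\xi_r=\xi'_r$, and letting $r\to1$ gives $\xi=\xi'$.

So $\Gamma$ is the closed graph of a bijection. It preserves the compact sets $\{C^{-1}\le|X_i|\le C\}$, whose interiors cover both spaces, so it is a homeomorphism. The last claim holds because a restriction of an exponential pair is exponential. ∎

**8.5.** Let $S_q\subset T_q$ and $S_\omega\subset T_\omega$ be the subalgebras generated by $X_1,\dots,X_m$. The spectrum of the quantum polydisc of radii $r_1,\dots,r_m$ in [S1] is the subset $\{|X_i|\le r_i\}$ of $M_K(S_q)$.

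**Corollary.** *There is a homeomorphism $M_K(S_q)\to M_K(S_\omega)$ which preserves the values $|X_i|$. In particular, the spectrum of a quantum polydisc is homeomorphic to the set of admissible points of the commutative polydisc with the same radii.*

*Proof.* Both spaces are divided into strata according to the set $I=\{i:|X_i|\ne0\}$. The stratum of $I$ is the space $M_K(T_I)$, where $T_I$ is the torus generated by the $X_i$ with $i\in I$. So Theorem 8.4 gives a bijection $\Psi$.

Let $\nu_j\to\nu$, where $\nu$ lies in the stratum of $I$. Let $\xi$ be a limit point of the net $\Psi(\nu_j)$. It also lies in the stratum of $I$. Passing to a subnet, we may assume that $\Psi(\nu_j)\to\xi$ and that all the $\nu_j$ lie in the stratum of one set $J\supset I$. The restrictions of $\nu_j$ and $\Psi(\nu_j)$ to $T_I$ correspond under Theorem 8.4. So do their limits, that is, $\xi=\Psi(\nu)$. Thus $\Psi$ is continuous, and the same argument applies to its inverse. ∎

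For example, let $m=2$ and $0<\rho_i\le|a_i|$. The Gauss point of the polydisc $|X_i-a_i|\le\rho_i$ survives quantization exactly when
$$\frac{\rho_1}{|a_1|}\cdot\frac{\rho_2}{|a_2|}\ \ge\ |q_{12}-1| .$$

## 9. Appendix: index of notations

| Subsection | Notation |
|---|---|
| 2.2 | $A_n$, $P_n$, $R$, $\partial_t$, admissible, $M(R)$ |
| 2.3 | tame system |
| 2.4 | $\lVert\delta\rVert_B$, $\varepsilon_B$, $D_B$, $\hat D_B$ |
| 2.5, 2.6 | $\rho$, Gauss norm |
| 3.1–3.4 | thickening, shrinking, adjunction, cost, exact |
| 4.2 | $Z_k$, $R_k$ |
| 5.1–5.5 | $\sigma$, contraction, centred, small operations |
| 7.1, 7.7 | $\operatorname{Fr}$, $\psi^\flat$, matched, $\Phi$ |
| 8.1, 8.2 | $T_q$, $T_\omega$, $M_K$, $\Gamma$, $\nu_r$, $\tilde\nu_r$ |
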